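\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\calG}{\mathcal{G}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title{Dynamical comparison for amenable actions in finite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
We prove that every amenable minimal action of a countable group on a finite-dimensional compact metrizable space has dynamical comparison, and that the same holds for \'etale groupoids. For non-amenable groups, this proves the finite-dimensional case of a conjecture of Gardella, Geffen, Kranz and Naryshkin. We also show that the type semigroup of every amenable Hausdorff ample groupoid is almost unperforated, and that a unital separable simple nuclear $C^*$--algebra with a Cartan subalgebra of finite-dimensional spectrum is either stably finite or purely infinite.
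\end{abstract}

A ping-pong table lets one cut a space into finitely many pieces and move them, without overlap, into a small part of itself. Dynamical comparison says that such moves are possible whenever invariant measures do not forbid them.

Let a countable group $G$ act on a compact metrizable space $X$. For $A$ closed and $U$ open, one writes $A\prec U$ if there are open sets $O_1,\dots,O_n$ covering $A$ and elements $g_i\in G$ such that the sets $g_iO_i$ are disjoint subsets of $U$. A minimal action has \emph{comparison} \cite{K} if $A\prec U$ whenever $U\neq\emptyset$ and $\mu(A)<\mu(U)$ for every invariant probability measure $\mu$. When there is no such measure, this says that all of $X$ fits into every non-empty open set.

Gardella, Geffen, Kranz and Naryshkin \cite{GGKN} proved comparison for the amenable minimal actions of groups with \emph{paradoxical towers}, which include acylindrically hyperbolic groups, and of direct products with such a factor. They conjectured that every amenable, minimal, topologically free action of a non-amenable group has a purely infinite crossed product. For amenable groups, comparison is known for minimal actions in polynomial growth \cite{N}, and for free finite-dimensional actions in subexponential growth \cite{DZ,KS}, for elementary amenable groups \cite{KN}, and for some groups of dynamical origin \cite{NP}. We also recall a recent announcement by Glasner and Liu concerning all amenable groups acting on zero-dimensional spaces. We have not been able to consult it; we do not use it, and we claim no priority for that case.

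Our main result makes no assumption on the group, and it holds for groupoids. Throughout, $\calG$ is a second countable, locally compact, Hausdorff, \'etale groupoid, with range and source maps $r,s$. Its unit space $X$ is compact, except in Theorem \ref{main:type}. We denote by $M(\calG)$ the compact, possibly empty, set of invariant probability measures on $X$. We write $A\prec U$ if $A$ is covered by the sources of finitely many open bisections whose ranges are disjoint subsets of $U$. We write $A\prec_m U$ if $A$ is covered by the sources of $m+1$ such families. The model to keep in mind is $\calG=G\ltimes X$, where bisections are made of sets $\{g\}\times O$.

\begin{thm}\label{main}
Suppose that $\calG$ is amenable and that $X$ has finite covering dimension $d$. Let $A\subseteq X$ be closed, and let $U\subseteq X$ be an open set meeting every orbit. Assume that $\mu(A)<\mu(U)$ for all $\mu\in M(\calG)$. Then $A\prec_d U$. If $\calG$ is minimal, then $A\prec U$.
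\end{thm}

The two assertions are Theorems \ref{thm:colours} and \ref{thm:minimal}. No freeness of any kind is required.

The plan of the proof has a loose parallel in the work of Abbott and Dahmani on property $P_{naive}$ \cite{AD}. They first modify a hyperbolic space so that the elements to be dealt with become elliptic. They then choose a direction escaping the quasi-fixed sets of these elements, and play ping-pong along it. A general group offers neither a hyperbolic space nor a ping-pong partner, so we cannot use their theorem, and we proceed in two steps inside the orbits instead. The hypothesis on measures gives a fractional way of moving $A$ into $U$, which we view as a weighted graph. We modify it until it has no short cycle, so that at a prescribed scale the moves satisfy no relation. Amenability then provides a mass on this local tree which is quasi-fixed, in the sense that neighbouring vertices see almost the same mass. Each point of $A$ leaves in a direction escaping the mass. Two points cannot arrive at the same place, since two disjoint half-trees would then carry too much of it.

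Several ingredients have precedents. Cancelling cycles and rounding on the remaining forest is a classical technique of combinatorial optimization \cite{LST}, and it has been used for measurable matchings in \cite{BKS}. The use of almost equivariant measures to carry ping-pong sets over to $X$ comes from \cite{GGKN}. What we add is a cancellation procedure which is continuous even in the presence of isotropy, and an exact rounding rule whose scale is fixed before the cancellation.

A first consequence is the conjecture of \cite{GGKN} in finite dimension, in particular for Cantor sets and manifolds. We do not settle it for infinite-dimensional spaces.

\begin{thm}\label{main:kirchberg}
Let a countable non-amenable group $G$ act amenably, minimally and topologically freely on a finite-dimensional compact metrizable space $X$. Then $C(X)\rtimes_r G$ is simple, nuclear and purely infinite.
\end{thm}

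R{\o}rdam \cite{R} constructed a simple nuclear $C^*$--algebra which is neither stably finite nor purely infinite. Whether this can happen for Cantor systems or ample groupoids is studied in \cite{RS,BL,RaS}, where the dichotomy is obtained under the hypothesis that the type semigroup is almost unperforated. This hypothesis can fail for non-amenable actions \cite{AE}. We show that amenability implies it, and we obtain the dichotomy for twisted groupoids in any finite dimension.

\begin{thm}\label{main:type}
The type semigroup of an amenable, second countable, Hausdorff ample groupoid is almost unperforated: if $(k+1)a\leq kb$ for some $k\geq1$, then $a\leq b$.
\end{thm}

\begin{thm}\label{main:cartan}
A unital separable simple nuclear $C^*$--algebra having a Cartan subalgebra with finite-dimensional spectrum is either stably finite or purely infinite.
\end{thm}

Finally, Theorem \ref{main} applies to all actions of amenable groups. Together with \cite{KS,K}, it gives the following.

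\begin{thm}\label{main:af}
Every free action of a countably infinite amenable group on a finite-dimensional compact metrizable space is almost finite. If the action is also minimal, its crossed product is $\mathcal Z$--stable.
\end{thm}

\section{Transports and short cycles}

This section produces a fractional solution to the comparison problem and removes its short cycles. Amenability plays no role in it.

For $\varphi\in C_c(\calG)$, define continuous functions on $X$ by
$$s_*\varphi(x)=\sum_{s(\gamma)=x}\varphi(\gamma),\qquad r_*\varphi(x)=\sum_{r(\gamma)=x}\varphi(\gamma).$$
A \emph{transport} from a closed set $A$ to an open set $U$ is a non-negative $\varphi\in C_c(\calG)$ such that
$$s_*\varphi>1\ \text{ on } A,\qquad r_*\varphi\leq 1,\qquad r(\supp\varphi)\subseteq U.$$

Fix a metric on $X$, and put $A^{\delta}=\{x: \dist(x,A)\leq\delta\}$ and $U^{-\delta}=\{x:\dist(x,X\setminus U)>\delta\}$. The function $\mu\mapsto\mu(U^{-\delta})-\mu(A^\delta)$ is lower semicontinuous, and it increases to $\mu(U)-\mu(A)$ as $\delta$ decreases to $0$. By compactness, if $\mu(A)<\mu(U)$ for all $\mu\in M(\calG)$, then there are $\delta,\kappa>0$ such that
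\begin{equation}\label{eq:gap}
\mu(U^{-\delta})-\mu(A^\delta)\geq\kappa\qquad\text{for all }\mu\in M(\calG).
\end{equation}

The first lemma is a fractional form of Tarski's theorem on invariant measures.

\begin{lemma}\label{lem:transport}
Let $A$ be closed, and let $U$ be an open set meeting every orbit. If $\mu(A)<\mu(U)$ for all $\mu\in M(\calG)$, then there is a transport from $A$ to $U$.
\end{lemma}

\begin{proof}
Choose $\delta$ as in \eqref{eq:gap}. By compactness of $X$, we may take it so small that $U^{-\delta}$ meets every orbit. Choose continuous $a,u\colon X\to[0,1]$ with $a=1$ on $A$, $\supp a\subseteq A^\delta$, $u=1$ on $U^{-\delta}$, and $\supp u\subseteq U$. Then $\mu(a)<\mu(u)$ for all $\mu\in M(\calG)$.

It suffices to find a non-negative $\varphi\in C_c(\calG)$ with $r_*\varphi\leq u$ and $s_*\varphi>a$. Suppose that there is none. Then the convex set $\{s_*\varphi:\varphi\geq0,\ r_*\varphi\leq u\}$ misses the open convex set $\{g\in C(X,\mathbb R):g>a\}$. By the Hahn--Banach theorem, there is a probability measure $\nu$ on $X$ such that $\nu(s_*\varphi)\leq\nu(a)$ whenever $\varphi\geq0$ and $r_*\varphi\leq u$. For non-negative $g\in C(X)$, put
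$$\lambda(g)=\sup\{\nu(s_*\varphi):\varphi\in C_c(\calG),\ \varphi\geq0,\ r_*\varphi\leq g\}.$$
Taking $\varphi$ supported on the units shows that $\lambda\geq\nu$. Hence $\lambda(u)\leq\nu(a)\leq\lambda(a)$.

The function $\lambda$ is monotone, homogeneous and superadditive. It is also subadditive. Indeed, if $r_*\varphi\leq g_1+g_2$, then $\varphi$ is the sum of the functions $\varphi_i=\varphi\cdot\frac{g_i}{g_1+g_2}\circ r$. These are continuous when extended by zero, and $r_*\varphi_i\leq g_i$.

Next let $\psi\geq0$ be compactly supported in an open bisection $B$, and suppose that $r_*\varphi\leq s_*\psi$. Translating $\varphi$ on the left by $B$ gives $\varphi'$ with $s_*\varphi'=s_*\varphi$ and $r_*\varphi'\leq r_*\psi$. By symmetry, $\lambda(s_*\psi)=\lambda(r_*\psi)$.

Since $\{u=1\}$ contains an open set meeting every orbit, there are finitely many such functions $\psi_j$ with $r_*\psi_j\leq u$ and $\sum_j s_*\psi_j\geq1$. Thus $1\leq\lambda(1)<\infty$. It follows that $\lambda/\lambda(1)$ belongs to $M(\calG)$, and this contradicts $\lambda(u)\leq\lambda(a)$.
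\end{proof}

We will work on invariant subspaces of dimension zero, which need not be compact. Recall that in a separable metric space of dimension at most zero, disjoint closed sets are separated by a clopen set, and every open cover is refined by a countable partition into clopen sets. We refer to \cite{HW} for dimension theory.

\begin{lemma}\label{lem:strata}
If $\dim X=d<\infty$, then $X=Y_0\cup\dots\cup Y_d$, where each $Y_i$ is invariant and $\dim Y_i\leq0$.
\end{lemma}

\begin{proof}
Let $Z\subseteq X$ be invariant, with $\dim Z\leq k$ and $k\geq1$. Take a countable basis of $Z$ whose members have boundaries $F_j$ in $Z$ of dimension at most $k-1$. Cover $\calG$ by countably many compact sets $L_i$, each contained in an open bisection. The set $r(L_i\cap s^{-1}F_j)$ is closed in $Z$ and homeomorphic to a subset of $F_j$. By the countable sum theorem, the union $Z'$ of these sets has dimension at most $k-1$. It is invariant and contains every $F_j$, so $Z\setminus Z'$ is invariant and has a basis of clopen sets. The lemma follows by induction.
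\end{proof}

For the rest of this section, $Y\subseteq X$ is invariant with $\dim Y\leq0$, and $\calG_Y=s^{-1}(Y)=r^{-1}(Y)$. A \emph{clopen bisection over $Y$} is a clopen subset of $\calG_Y$ which $r$ and $s$ map homeomorphically onto clopen subsets of $Y$.

\begin{lemma}\label{lem:step}
Let $\psi\in C_c(\calG)$ be non-negative, with support in an open bisection $B$, and let $\delta>0$. There are a clopen bisection $E\subseteq\supp\psi$ over $Y$ and a non-negative locally constant function $f$ on $\calG_Y$, vanishing outside $E$, such that $\psi-2\delta\leq f\leq\psi$ on $\calG_Y$.
\end{lemma}

\begin{proof}
Let $g$ be the restriction of $s_*\psi$ to $Y$. For $j\geq1$, choose a clopen set $O_j\subseteq Y$ with $\{g\geq(j+1)\delta\}\subseteq O_j\subseteq\{g>j\delta\}$. These sets decrease and are eventually empty. Put
$$E=B\cap s^{-1}(O_1)=\supp\psi\cap s^{-1}(O_1),$$
and let $f=\delta\sum_j1_{O_j}\circ s$ on $E$. The first expression shows that $E$ and $r(E)$ are relatively open. The second shows that they are relatively closed, because $r$ is a homeomorphism on the compact set $\supp\psi$.
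\end{proof}

A finite family $E_1,\dots,E_n$ of clopen bisections over $Y$ defines a bipartite graph, which we call a \emph{clopen graph}. Its vertices are a left copy and a right copy of $Y$. Its edge set is the abstract disjoint union $E=\bigsqcup_kE_k$. An edge $e\in E_k$ has \emph{label} $k$, and it joins the left vertex $s(e)$ to the right vertex $r(e)$. Each vertex meets at most one edge of each label.

Two parallel edges count as a cycle of length $2$. A closed non-backtracking walk of positive length is either a cycle or contains a shorter cycle.

A \emph{weight} is a locally constant function $f\colon E\to[0,\infty)$. Its \emph{load} at a vertex is the sum of $f$ over the edges at that vertex. Its \emph{support} $\{f>0\}$ is again a clopen graph.

The next proposition is the first of the two steps described in the introduction.

\begin{prop}[Removing short cycles]\label{prop:cycles}
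Let $f$ be a weight on a clopen graph, with all right loads at most $1$. For every $N$ and every $\varepsilon>0$, there is a weight $f'$ on this graph such that
\begin{enumerate}
\item $f$ and $f'$ have the same right loads;
\item their left loads differ by at most $\varepsilon$;
\item the support of $f'$ has no cycle of length at most $N$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the words $w=(k_1,\dots,k_{2\ell})$ in the labels, with $2\leq 2\ell\leq N$ and $k_i\neq k_{i+1}$ for $i<2\ell$. There are finitely many, and we treat them in order of increasing length. Treating $w$ will remove from the support all cycles which read $w$ from a left vertex. It will preserve the right loads, change the left loads by as little as we wish, and never enlarge the support. This will prove the proposition.

Fix $w$. We keep the name $f$ for the current weight, whose support has no cycle of length less than $2\ell$. Let $D\subseteq Y$ be the clopen set of left vertices from which one can read $w$ in the original graph. For $y\in D$, let $e_1(y),\dots,e_{2\ell}(y)$ be the edges of this walk, and let $\theta(y)$ be its terminal vertex. Each $e_i$ is a homeomorphism from $D$ onto a clopen subset of $E$, and $\theta$ is a homeomorphism from $D$ onto a clopen subset of $Y$. The set
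$$Z=\{y\in D:\theta(y)=y\text{ and }f(e_i(y))>0\text{ for all }i\}$$
is closed in $Y$. For $y\in Z$, the walk is a cycle, since there is no shorter cycle in the support. Its edges are therefore distinct, and $y$ has a neighbourhood $O\subseteq D$ for which the sets $e_i(O)$ are pairwise disjoint. Refine the cover of $Y$ formed by these neighbourhoods and $Y\setminus Z$ to a countable clopen partition. Let $O_1,O_2,\dots$ be the pieces which meet $Z$.

We treat these pieces one after the other. Choose numbers $\varepsilon_j>0$ with a sum as small as desired. At step $j$, define a function on $Y$, using the current weight, by
$$c(y)=\begin{cases}\min\{f(e_i(y)):i\text{ odd}\}&\text{if }y\in O_j\text{ and all }f(e_i(y))>0,\\ 0&\text{otherwise.}\end{cases}$$
We would like to push the amount $c(y)$ along the walk from $y$. Near a point with isotropy this walk may fail to close up, so we damp the amount along the orbits of $\theta$. Put
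$$t(y)=\inf_{n\in\mathbb Z}\big(c(\theta^ny)+\varepsilon_j|n|\big),$$
where $c(\theta^ny)$ is read as $0$ if $\theta^ny$ is undefined. Since $c\leq1$, only the terms with $|n|\leq1/\varepsilon_j$ matter. Each $\theta^n$ has a clopen domain, so $t$ is locally constant. Moreover,
\begin{itemize}
\item $0\leq t\leq c$, and $t=c$ at the fixed points of $\theta$;
\item $|t(y)-t(\theta^{-1}y)|\leq\varepsilon_j$ for all $y\in Y$, where the second term is read as $0$ if it is undefined.
\end{itemize}

For every $y\in O_j$, subtract $t(y)$ from $f(e_i(y))$ for odd $i$, and add it for even $i$. The sets $e_i(O_j)$ are clopen and disjoint, so the result is a weight. An edge of weight zero keeps weight zero. At each interior vertex of a walk, the two changes cancel. Thus the right loads do not change, and the load at a left vertex $y$ changes by $t(\theta^{-1}y)-t(y)$, which is at most $\varepsilon_j$ in absolute value. If $y\in Z\cap O_j$, then $t(y)=c(y)$, so after this step some edge of its cycle has weight zero.

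For each $i$, the sets $e_i(O_j)$ belong to a clopen partition of $E$. Hence each edge has a neighbourhood which is affected by at most $2\ell$ steps. The weights therefore stabilize locally to a weight with the required properties.
\end{proof}

\section{Ping-pong in a forest}

We use amenability in its usual form for \'etale groupoids \cite[Section 5.6]{BO}, normalized using the compactness of $X$. For every compact $K\subseteq\calG$ and $\varepsilon>0$, there is a non-negative $m\in C_c(\calG)$ such that $r_*m=1$ and
\begin{equation}\label{eq:amenable}
\sum_{r(\zeta)=s(\gamma)}|m(\zeta)-m(\gamma\zeta)|<\varepsilon\qquad\text{for all }\gamma\in K.
\end{equation}

In the following lemma, $\omega(v,e)$ should be thought of as the mass that the vertex $v$ sees beyond the edge $e$. It is essential that $N$ does not depend on the graph.

\begin{lemma}[Location of the mass]\label{lem:mass}
Suppose that $\calG$ is amenable. Let $Y\subseteq X$ be invariant with $\dim Y\leq0$, let $K\subseteq\calG$ be compact, and let $\varepsilon>0$. There is an integer $N$ with the following property.

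Let $F$ be a clopen graph over $Y$, with all its edges in $K$ and with no cycle of length at most $N$. Then there are numbers $\omega(v,e)\geq0$, for each edge $e$ of $F$ and each endpoint $v$ of $e$, such that
\begin{enumerate}
\item $\sum_{e\text{ at }v}\omega(v,e)\leq1$ for every vertex $v$;
\item $\omega(x,e)+\omega(y,e)\geq1-\varepsilon$ if $e$ has left endpoint $x$ and right endpoint $y$;
\item the value of $\omega$ at the left endpoint of $e$ is a locally constant function of $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $m$ as in \eqref{eq:amenable}. By a partition of unity, it is a sum of $p$ non-negative functions supported in open bisections. Apply Lemma \ref{lem:step} to each of them, with $\delta=\varepsilon/8p$. We obtain a locally constant function $m'=m_1+\dots+m_p\leq m$ on $\calG_Y$, where $m_j$ vanishes outside a clopen bisection $D_j$. The sum of $m-m'$ over any range fibre is at most $\varepsilon/4$. Since $2\min\{a,b\}=a+b-|a-b|$, we get
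\begin{equation}\label{eq:overlap}
\sum_{r(\zeta)=s(\gamma)}\min\{m'(\zeta),m'(\gamma\zeta)\}\geq1-\varepsilon\qquad\text{for all }\gamma\in K\cap\calG_Y.
\end{equation}
Put $N=2p$, and let $F$ be as in the statement.

Define a bipartite graph $\widetilde F$ on a left copy and a right copy of $\{\zeta\in\calG_Y:m'(\zeta)>0\}$. For each edge $e$ of $F$ and each left vertex $\zeta$ with $r(\zeta)=s(e)$ and $m'(e\zeta)>0$, join $\zeta$ to the right vertex $e\zeta$ by an edge, called a lift of $e$. The range map induces a map $\widetilde F\to F$ which is injective on the edges at each vertex.

The source map is constant on each component of $\widetilde F$, and $m'$ is positive at no more than $p$ points of a source fibre. So each component has at most $N$ vertices. A cycle in it would project to a closed non-backtracking walk of length at most $N$ in $F$. Therefore every component of $\widetilde F$ is a finite tree.

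Let $\tilde v$ be a vertex of $\widetilde F$ over $v$, let $T$ be its component, and let $e$ be an edge of $F$ at $v$. If $e$ has a lift at $\tilde v$, let $\rho(\tilde v,e)$ be the proportion of the vertices of $T$ which this lift separates from $\tilde v$. Otherwise let $\rho(\tilde v,e)=0$. Define
$$\omega(v,e)=\sum_{\tilde v\text{ over }v}m'(\tilde v)\,\rho(\tilde v,e).$$
Different edges at $\tilde v$ cut off disjoint half-trees, so $\sum_e\rho(\tilde v,e)\leq1$. As $r_*m'\leq1$, this proves (1). The values of $\rho$ at the two ends of a lift add up to $1$, so (2) follows from \eqref{eq:overlap}.

For (3), write $\omega(x,e)=\sum_jm_j(\zeta_j)\rho(\zeta_j,e)$. Here $\zeta_j$ is the element of $D_j$ with range $x$, and the term is omitted if $\zeta_j$ does not exist or $m_j(\zeta_j)=0$. The set of terms present is locally constant, and each $\zeta_j$ depends continuously on $e$. The vertices of the tree containing $\zeta_j$ correspond bijectively to the sequences of fewer than $N$ labels, with consecutive labels distinct, which can be read in $\widetilde F$ from $\zeta_j$. Whether a given sequence can be read is a clopen condition on $\zeta_j$, because $F$ is a clopen graph and $m'$ is locally constant. Hence each term is locally constant.
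\end{proof}

\begin{prop}\label{prop:pingpong}
Suppose that $\calG$ is amenable and that there is a transport from $A$ to $U$. Let $Y\subseteq X$ be invariant with $\dim Y\leq0$. Then $A\cap Y$ is covered by the sources of finitely many open bisections of $\calG$ whose ranges are disjoint subsets of $U$. These bisections can be chosen subordinate to any given open cover of $\calG$.
\end{prop}

\begin{proof}
Let $\varphi$ be a transport. As $A$ is compact, after multiplying $\varphi$ by a constant slightly less than $1$, there is $\eta>0$ such that
$$r_*\varphi\leq1-\eta,\qquad s_*\varphi\geq1+2\eta\ \text{ on }A.$$
Let $N$ be given by Lemma \ref{lem:mass} for $K=\supp\varphi$ and $\varepsilon=\eta/3$.

Write $\varphi=\varphi_1+\dots+\varphi_n$, where $\varphi_k\geq0$ is supported in an open bisection $B_k$ subordinate to the given cover. Applying Lemma \ref{lem:step} to each $\varphi_k$ gives clopen bisections $E_k\subseteq B_k\cap K$ over $Y$ and a weight on the resulting clopen graph. Its right loads are at most $1-\eta$, and we can arrange that its left loads are at least $1+\eta$ on $A\cap Y$. Proposition \ref{prop:cycles} then gives a weight $f$ such that
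\begin{itemize}
\item the right loads are at most $1-\eta$;
\item the left loads are at least $1$ on $A\cap Y$;
\item the support $F$ has no cycle of length at most $N$.
\end{itemize}

Let $\omega$ be given by Lemma \ref{lem:mass} for $F$. Call an edge $e$ of $F$, with left endpoint $x$, \emph{escaping} if
$$\omega(x,e)\leq f(e).$$
The set $P$ of escaping edges is clopen in $F$. Every $x\in A\cap Y$ is the left endpoint of an escaping edge, since the set of edges of $F$ at $x$ is non-empty and
$$\sum_{e\text{ at }x}\omega(x,e)\leq1\leq\sum_{e\text{ at }x}f(e).$$

We claim that two distinct escaping edges $e,e'$ cannot have the same right endpoint $y$. Otherwise, properties (1) and (2) of $\omega$ give
$$1\geq\omega(y,e)+\omega(y,e')\geq2\Big(1-\frac\eta3\Big)-f(e)-f(e')\geq2-\frac{2\eta}3-(1-\eta)=1+\frac\eta3,$$
which is absurd.

Let $P_k$ be the set of escaping edges with label $k$. By the claim, the sets $R_k=r(P_k)$ are disjoint. They are open in $Y$ and contained in $U$. With the convention that the distance to the empty set is infinite, the sets
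$$W_k=\{x\in U:\dist(x,R_k)<\dist(x,Y\setminus R_k)\}$$
are open in $X$, pairwise disjoint, and contain the respective sets $R_k$. The bisections $B_k\cap r^{-1}(W_k)$ contain the sets $P_k$, and so they are as required.
\end{proof}

\begin{thm}\label{thm:colours}
Suppose that $\calG$ is amenable and $\dim X=d<\infty$. Let $A$ be closed, and let $U$ be an open set meeting every orbit, with $\mu(A)<\mu(U)$ for all $\mu\in M(\calG)$. Then $A\prec_dU$.
\end{thm}

\begin{proof}
Lemma \ref{lem:transport} provides a transport from $A$ to $U$. Apply Proposition \ref{prop:pingpong} to each of the $d+1$ sets of Lemma \ref{lem:strata}.
\end{proof}

We now turn to ample groupoids, whose unit space $X$ is locally compact and totally disconnected. The \emph{type semigroup} consists of the compact open subsets of $X\times\mathbb N$, where two sets are identified if they are the source and the range of a compact open bisection of $\calG\times(\mathbb N\times\mathbb N)$. Addition is given by disjoint union, and $a\leq b$ means that $a+c=b$ for some $c$.

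\begin{proof}[Proof of Theorem \ref{main:type}]
Represent $a$ and $b$ by compact open sets $A$ and $U$. Let $\mathcal H$ be the restriction of $\calG\times(\mathbb N\times\mathbb N)$ to $A\cup U$. It is amenable, and its unit space is compact and zero-dimensional. The inequality $(k+1)a\leq kb$ gives finitely many compact open bisections $B_j$ of $\mathcal H$ with
$$\sum_j1_{s(B_j)}=(k+1)1_A,\qquad\sum_j1_{r(B_j)}\leq k1_U.$$
Thus $\frac1k\sum_j1_{B_j}$ is a transport from $A$ to $U$. By Proposition \ref{prop:pingpong}, $A$ is covered by the sources of finitely many open bisections with disjoint ranges in $U$. Shrink them to compact open bisections whose sources partition $A$. Their union witnesses $a\leq b$.
\end{proof}

Some dependence on $d$ is unavoidable in Theorem \ref{thm:colours}. Let $A=\mathbb RP^d$ and $U=S^d$, and consider the equivalence relation on $A\sqcup U$ with classes $\{[x],x,-x\}$. It is \'etale and amenable, and $\mu(U)=2\mu(A)>0$ for every invariant probability measure. If $A\prec_mU$, then $\mathbb RP^d$ has a finite open cover of multiplicity at most $2(m+1)$ by sets over which the double cover is trivial. The Borsuk--Ulam theorem forces $2(m+1)\geq d+1$. This example is not minimal and is not presented as a group action. Can a similar obstruction occur for an amenable minimal action of a group on an infinite-dimensional space?

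\section{Minimal actions}

To pass from $\prec_d$ to $\prec$, we first move all of $A$ except for a remainder of very small measure. This reduction is modelled on \cite{KS,N}. Call a Borel set \emph{null} if it has measure zero for every $\mu\in M(\calG)$. We need many sets with null boundary. For free actions the following lemma is known \cite{Sz}, and we include a proof which allows isotropy.

\begin{lemma}\label{lem:small}
Suppose that $\dim X=d<\infty$ and that every orbit is infinite. If $C\subseteq O$, with $C$ closed and $O$ open, then there is an open set $V$ with null boundary such that $C\subseteq V\subseteq\overline V\subseteq O$.
\end{lemma}

\begin{proof}
Consider tuples $(L,\theta_0,\dots,\theta_d)$, where $L\subseteq X$ is closed, each $\theta_i$ is the homeomorphism induced by an open bisection whose source contains $L$, and the sets $\theta_iL$ are disjoint. By second countability, there is a countable family of such tuples such that any $d+1$ distinct points of an orbit are of the form $\theta_0x,\dots,\theta_dx$, with $x\in L$, for some tuple of the family.

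For a given tuple, consider the functions $h\in C(X,\mathbb R)$ for which the map $(h\circ\theta_i)_i\colon L\to\mathbb R^{d+1}$ omits $0$. They form an open set. This set is dense. Indeed, since $\dim L\leq d$, every continuous map $L\to\mathbb R^{d+1}$ is a uniform limit of maps omitting $0$ \cite[Chapter VI]{HW}, and a small perturbation of $h$ on the disjoint closed sets $\theta_iL$ extends to a small perturbation on $X$.

By Baire's theorem, there is $h$ which is positive on $C$, negative outside $O$, and whose zero set $Z$ meets each orbit in at most $d$ points. Put $V=\{h>0\}$, so that $\partial V\subseteq Z$.

Fix $k\geq1$. Since orbits are infinite, $Z$ has a finite Borel partition such that, on each piece, there are $k$ maps induced by bisections and having disjoint images. Each point of $X$ lies in at most $d$ of all these images, because its orbit contains at most $d$ points of $Z$. Hence $k\mu(Z)\leq d$ for every $\mu\in M(\calG)$. As $k$ is arbitrary, $Z$ is null.
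\end{proof}

\begin{thm}\label{thm:minimal}
Suppose that $\calG$ is amenable and minimal, and that $\dim X=d<\infty$. Let $A$ be closed and let $U$ be open and non-empty, with $\mu(A)<\mu(U)$ for all $\mu\in M(\calG)$. Then $A\prec U$.
\end{thm}

\begin{proof}
If $X$ is finite, it is a single orbit and $|A|<|U|$, so the result is clear. Assume that $X$ is infinite. By minimality it has no isolated point, and every orbit meets every non-empty open set infinitely often. So, given $k$ and a non-empty open set $W$, every point has an open neighbourhood $W'$ which is the source of $k$ open bisections with disjoint ranges in $W$.

This has two consequences. First, every point has neighbourhoods of uniformly small measure. Second, taking $k=d+1$, for every non-empty open $W$ there is a non-empty open $W'$ such that
\begin{equation}\label{eq:reserve}
C\prec_dW'\ \Longrightarrow\ C\prec W\qquad\text{for all closed sets }C.
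\end{equation}
If $M(\calG)$ is empty, the theorem follows from \eqref{eq:reserve} with $W=U$ and from Theorem \ref{thm:colours}. Assume from now on that it is non-empty.

By \eqref{eq:gap}, there is a non-empty open $W\subseteq U$ such that $\mu(A)<\mu(U\setminus\overline W)$ for all $\mu\in M(\calG)$. Let $W'$ be as in \eqref{eq:reserve}. Apply \eqref{eq:gap} to $A$ and $U\setminus\overline W$, and then use Lemma \ref{lem:small}. This gives a closed set $A_0\supseteq A$ and an open set $U_0\subseteq U\setminus\overline W$, both with null boundary, and $\kappa>0$ such that $\mu(U_0)-\mu(A_0)\geq\kappa$ for all $\mu\in M(\calG)$.

Again by Lemma \ref{lem:small}, we can cover $\calG$ by open bisections $B_1,B_2,\dots$ such that $s(B_n)$ has null boundary and $B_n$ has compact closure in a larger open bisection. Let $\theta_n\colon s(B_n)\to r(B_n)$ be the induced homeomorphism. It extends to a neighbourhood of $\overline{s(B_n)}$, preserving all invariant measures. Hence $\theta_n$ and its inverse preserve the property of having null boundary. Define inductively
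$$V_n=\operatorname{int}(A_{n-1})\cap\theta_n^{-1}(U_{n-1}),\qquad A_n=A_{n-1}\setminus V_n,\qquad U_n=U_{n-1}\setminus\overline{\theta_nV_n}.$$
The sets $A_n$ are closed, the sets $U_n$ and $V_n$ are open, and all have null boundary. In particular, $\mu(U_n)-\mu(A_n)$ does not depend on $n$.

Put $A_\infty=\bigcap_nA_n$ and $U_\infty=\bigcap_nU_n$. Then $\mu(U_\infty)\geq\kappa$ for all $\mu\in M(\calG)$. For each $n$, the set $A_\infty\cap\theta_n^{-1}(U_\infty)$ lies in $\partial A_{n-1}$. So the union $S$ of the orbits meeting $A_\infty$ intersects $U_\infty$ in a null set. If $\mu(S)>0$ for some $\mu\in M(\calG)$, then the normalized restriction of $\mu$ to $S$ is an invariant measure vanishing on $U_\infty$, which is impossible. Thus $A_\infty$ is null.

By minimality, $\mu(W')>0$ for all $\mu\in M(\calG)$. The compact sets $\{\mu\in M(\calG):\mu(A_n)\geq\mu(W')\}$ therefore decrease to the empty set, and one of them is empty. For this $n$, Theorem \ref{thm:colours} and \eqref{eq:reserve} give $A_n\prec W$. The rest of $A$ is covered by $V_1,\dots,V_n$, and the sets $\theta_iV_i$ are disjoint subsets of $U\setminus W$. Hence $A\prec U$.
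\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main:af}]
We use the following result of Kerr and Szab\'o \cite[Theorem A]{KS}. Let a countably infinite amenable group act freely on a compact metrizable space which has a basis of open sets with null boundary. Suppose that there is $m$ such that, whenever $O$ and $U$ are non-empty open sets with $\mu(O)<\mu(U)$ for all invariant probability measures $\mu$, one has $A\prec_mU$ for all closed $A\subseteq O$. Then the action is almost finite.

In our situation the basis is given by Lemma \ref{lem:small}. Since the group is amenable, the action is amenable and every orbit closure carries an invariant probability measure. A set $U$ as above therefore meets every orbit, and Theorem \ref{thm:colours} applies with $m=\dim X$. This proves the first assertion. The second follows, since free minimal almost finite actions of infinite groups have $\mathcal Z$--stable crossed products \cite[Theorem 12.4]{K}.
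\end{proof}

\section{Pure infiniteness}

Recall that a unital $C^*$--algebra other than $\mathbb C$ is simple and purely infinite if and only if, for every non-zero positive element $b$, there is an element $z$ with $z^*bz=1$.

Let $\Sigma$ be a twist over $\calG$. The reduced algebra $C^*_r(\calG,\Sigma)$ is a completion of the compactly supported continuous sections of a line bundle over $\calG$. Restriction to the units defines a faithful conditional expectation $\mathbb E$ onto $C(X)$ \cite{Re}. One says that $\calG$ is \emph{topologically principal} if the points with trivial isotropy are dense in $X$. The passage from comparison to pure infiniteness is known \cite{Ma}. We give the short argument in order to include twists.

\begin{prop}\label{prop:pi}
Suppose that $\calG$ is amenable, minimal and topologically principal, that $\dim X<\infty$, and that $M(\calG)=\emptyset$. Then $C^*_r(\calG,\Sigma)$ is simple and purely infinite for every twist $\Sigma$.
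\end{prop}

\begin{proof}
As there is no invariant measure, $X$ is infinite, and so it has no isolated point. In particular the algebra is not $\mathbb C$.

Let $b$ be positive and non-zero, normalized so that $\|\mathbb E(b)\|=1$. Choose a compactly supported section $b'$ with $\|b-b'\|<1/8$, and a point $x$ with trivial isotropy such that $\mathbb E(b)(x)>1/2$. The set $\supp b'\setminus X$ is compact and contains no arrow from $x$ to $x$. Hence there is a continuous $h\colon X\to[0,1]$ with $h(x)=1$ and $hb'h=h\mathbb E(b')h$. The function $g=h\mathbb E(b)h$ satisfies $\|hbh-g\|\leq1/4$, and the open set $U=\{g>1/2\}$ is non-empty.

Let $X=Y_0\cup\dots\cup Y_d$ be as in Lemma \ref{lem:strata}, and choose disjoint non-empty open subsets $U_0,\dots,U_d$ of $U$. By Lemma \ref{lem:transport}, there is a transport from $X$ to each $U_i$. Apply Proposition \ref{prop:pingpong} to $Y_i$ and $U_i$, with a cover of $\calG$ trivializing the line bundle. Altogether, we obtain finitely many open bisections $B_j$, with disjoint ranges in $U$ and with sources covering $X$, over which the line bundle is trivial.

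Let $(p_j)$ be a partition of unity subordinate to the sources. There are sections $v_j$ supported in $B_j$ with $v_j^*v_j=p_j$. Put $v=\sum_jv_j$. Since the ranges are disjoint, $v_i^*v_j=v_i^*gv_j=0$ for $i\neq j$. Therefore $v^*v=1$ and $v^*gv\geq1/2$. It follows that $y=v^*hbhv\geq1/4$, and $z=hvy^{-1/2}$ satisfies $z^*bz=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:kirchberg}]
The groupoid $G\ltimes X$ is amenable, minimal and topologically principal. An amenable action of a non-amenable group preserves no probability measure, so Proposition \ref{prop:pi} applies. Crossed products by amenable actions on compact spaces are nuclear \cite[Chapter 4]{BO}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:cartan}]
By Renault's theorem \cite{Re}, the algebra is $C^*_r(\calG,\Sigma)$ for a twist $\Sigma$ over a second countable, locally compact, Hausdorff, topologically principal \'etale groupoid $\calG$, whose unit space is the spectrum of the Cartan subalgebra. This space is compact since the algebra is unital. Simplicity implies that $\calG$ is minimal, and nuclearity implies that it is amenable \cite{T}.

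If $\mu\in M(\calG)$, then $\mu\circ\mathbb E$ is a tracial state. It is faithful by simplicity, so the algebra is stably finite. If $M(\calG)$ is empty, the algebra is purely infinite by Proposition \ref{prop:pi}.
\end{proof}

\end{document}
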